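\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Vortex patches for 3D compressible Euler]{Vortex Patches for the Three-Dimensional\\ Compressible Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we solve the vortex patch problem, locally in time, for the three-dimensional compressible Euler equations with a general equation of state and variable entropy. The vorticity and the entropy gradient may jump across a surface of class $C^{1+\sigma}$, $0<\sigma<1$, and are $C^\sigma$ on both sides of it. We construct a unique solution and show that it keeps this structure. For $\sigma>1/4$ the patch can be combined with any smooth pressure, with no compatibility condition. For smaller $\sigma$ it is enough that the vorticity and the entropy gradient have more than $1/4$ of a derivative in $L^2$. The known low regularity theory requires the vorticity to be continuous. The proof combines the H\"older estimate of Gancedo and Garc\'ia-Ju\'arez for even singular integrals on patches with dispersive estimates for the sound that the patch emits.
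\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In this paper we study the compressible Euler equations in $\R^3$,
\begin{equation}\label{euler}
D_tp+\rho c^2\dv v=0,\qquad \rho D_tv+\nabla p=0,\qquad D_tS=0,\qquad D_t=\partial_t+v\cdot\nabla .
\end{equation}
The unknown $U=(p,v,S)$ consists of the pressure, the velocity and the entropy. The density $\rho=\rho(p,S)$ is a given function, and the sound speed is defined by $c^{-2}=\partial_p\rho$. Our interest is in data whose vorticity $\omega=\curl v$ is discontinuous across the boundary of a bounded domain $D$. If $\partial D$ is of class $C^{1+\sigma}$ and the vorticity is $C^\sigma$ on each side, the vortex patch problem asks for a solution that retains this form.

For incompressible fluids the answer is classical. Planar patches stay regular for all time, by the theorems of Chemin \cite{Chemin} and of Bertozzi and Constantin \cite{BertozziConstantin}. In three dimensions the local theory is due to Gamblin and Saint Raymond \cite{GSR}; see also \cite{Huang,CoutandShkoller}. These works rest on the fact that $\nabla v$ is obtained from $\omega$ through singular integrals with even kernels, which are bounded on regular patches.

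For \eqref{euler}, energy estimates give local solutions in $H^s$ for $s>5/2$ \cite{Majda}. Irrotational isentropic flows obey a quasilinear wave equation, and Strichartz estimates lower the exponent \cite{BahouriChemin,Tataru}, down to $s>2$ \cite{SmithTataru}. Building on the wave-transport structure of \cite{LukSpeck}, Disconzi, Luo, Mazzone and Speck \cite{DLMS} and Wang \cite{Wang} reached $s>2$ for flows with vorticity in $H^{2+}$. Andersson and Zhang \cite{AnderssonZhang} lowered the vorticity to $H^2$, and to $H^{3/2+}$ when the velocity and the density belong to $H^{5/2}$. See \cite{Zhang} for the planar case. In all of these results the vorticity is continuous, whereas a patch has vorticity no better than $H^{1/2-}$. Jumps of first derivatives are allowed in the theory of gradient waves \cite{Metivier,SableTougeron}, but that theory asks for many derivatives of the surface and of the solution on each side. Planar patches also appear as incompressible limits of compressible flows with regularized data \cite{DutrifoyHmidi}. To our knowledge, existence for $C^{1+\sigma}$ patches in \eqref{euler} has remained open.

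The obstacle is sound. Even if the pressure is initially constant and $\dv v=0$, the quantity $D_t\dv v=-\tr(\nabla v)^2$ generally jumps across $\partial D$. The patch therefore emits a wave whose pressure has less than $5/2$ derivatives in $L^2$. This is below the range in which energy estimates bound $\dv v$. The wave then travels through a medium that is merely Lipschitz, and it deforms the patch in turn.

Here we prove that patches nevertheless exist and persist. Our starting point is the estimate of Gancedo and Garc\'ia-Ju\'arez \cite{GG}. For a Riesz transform $R$ of even order, it controls $R1_D$ in $C^\sigma$ on either side of $\partial D$, and the bound is linear in the $C^{1+\sigma}$ seminorm of the surface. Related bounds are found in \cite{Depauw,MOV,MMV}, and \cite{GG2} applies the estimate to viscous incompressible fluids. We use both of its features. Since it holds away from the boundary, it can be superposed over nested surfaces. This gives an algebra, preserved by $R$, that contains smooth approximations of the patch and accommodates vortex stretching. Since it is linear in the highest norm, our time of existence depends on the patch only through its $C^{1+\sigma_0}$ size, for any fixed $\sigma_0>0$.

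The sound is measured by the two material derivatives $D_t\dv v$ and $D_t^2v$. They solve an acoustic system whose sources are as rough as the vorticity in space, but vary slowly along trajectories. An elliptic correction at each frequency removes these sources. Several ingredients come from earlier work. Energies built on material derivatives are standard in free boundary problems; see \cite{LindbladLuo}. An elliptic splitting of the velocity is used in \cite{Wang}. Strichartz estimates on short, frequency dependent time intervals go back to \cite{BahouriChemin,Tataru}. Writing $\dv v$ as a material derivative in order to gain regularity along trajectories is a familiar device for viscous compressible flow; see \cite{Hoff}. Approximation of patches by a smoothed Heaviside function is used in \cite{Radu}.

The paper is organized in two further sections. Section \ref{sec:main} states Theorem \ref{main} and deduces from it Theorem \ref{cor}, which concerns data with no compatibility condition. Section \ref{sec:proof} proves Theorem \ref{main}. We first treat singular integrals on nested patches (Subsection \ref{sub:nested}), derive the acoustic system (Subsection \ref{sub:eq}) and approximate the data (Subsection \ref{sub:data}). The a priori estimates for the sound and for the patch occupy Subsections \ref{sub:sound} and \ref{sub:patch}. Subsection \ref{sub:limit} passes to the limit.

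\section{Main Result}\label{sec:main}

We measure $p$ and $S$ from their values at infinity. The function $\rho$ is smooth on an open set $\cO\subset\R^2$ containing the origin, and satisfies $\rho>0$ and $\partial_p\rho>0$ there. We fix a compact set $\cO_0\subset\cO$. With the convention $(\nabla v)_{ij}=\partial_jv_i$, we associate with a state $U$ the quantities
$$
b=\dv v,\qquad a=-\rho^{-1}\nabla p,\qquad W=(\beta,\eta),
$$
where
\begin{equation}\label{defW}
\beta=\dv a-\tr(\nabla v)^2,\qquad \eta=\nabla(c^2b)+c^2b\,\nabla\log\rho+ba-(\nabla v)^{\top}a .
\end{equation}
For a solution of \eqref{euler} one has $a=D_tv$, $\beta=D_tb$ and $\eta=D_ta$. The expressions \eqref{defW} make sense as distributions when $U\in H^1\cap W^{1,12}$.

Let $P_k$, $k\ge0$, be the inhomogeneous Littlewood-Paley projections, with $P_{\le k}=P_0+\dots+P_k$ and $P_{>k}=I-P_{\le k}$. We write $\|\cdot\|_r$ for the $L^r(\R^3)$ norm and
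$$
\|f\|_{B^\alpha}=\sup_{k\ge0}2^{k\alpha}\|P_kf\|_2 ,
$$
so that $H^\alpha\subset B^\alpha$. The H\"older seminorm on a set $\Omega$ is denoted by $[f]_{\gamma,\Omega}$, and we omit $\Omega$ when it is $\R^3$. The piecewise H\"older norm is
$$
\|f\|_{C^\gamma_D}=\|f\|_\infty+[f]_{\gamma,D}+[f]_{\gamma,\R^3\setminus\overline D}.
$$
Every bounded $C^{1+\sigma}$ domain can be written as $D=\Psi(D_*)$, where $D_*$ is a smooth bounded domain and $\Psi$ is a bi-Lipschitz diffeomorphism of $\R^3$ with $\nabla\Psi\in C^\sigma$. We fix $D_*$ and measure $D$ through $\Psi$. Our main result is the following.

\begin{thm}\label{main}
Let $1/4<\alpha<1/2$ and $0<\sigma_0\le\sigma<\alpha+1/2$. Let $D=\Psi(D_*)$, and let $U_0$ be such that $(p_0,S_0)$ takes values in $\cO_0$. Assume that
\begin{equation}\label{hypM}
\|\nabla\Psi\|_{C^{\sigma_0}}+\|\nabla\Psi^{-1}\|_\infty+\|U_0\|_{H^1\cap W^{1,12}}+\|(\omega_0,\nabla S_0)\|_{C^{\sigma_0}_D}+\|W_0\|_{B^\alpha}\le M
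\end{equation}
and that
$$
\Lambda=1+\|\nabla\Psi\|_{C^\sigma}+\|(\omega_0,\nabla S_0)\|_{C^\sigma_D}<\infty .
$$
Then there are $T,C,\delta>0$, $q>2$, and a solution $U\in C([0,T];L^2)$ of \eqref{euler} with $U(0)=U_0$, with the following properties.
\begin{enumerate}
\item The solution satisfies
$$
\sup_{t\le T}\big(\|U\|_{H^1\cap W^{1,12}}+\|W\|_{B^\alpha}\big)+\|\nabla U\|_{L^q(0,T;L^\infty)}+\|(\nabla p,\dv v)\|_{L^q(0,T;C^\delta)}\le C.
$$
\item If $X$ is the flow of $v$, then $D(t)=X(D,t)$ is a $C^{1+\sigma}$ domain for every $t\in[0,T]$, and
$$
\|\nabla X(t)\|_{C^\sigma_D}+\|(\omega,\nabla S)(t)\|_{C^\sigma_{D(t)}}\le C\Lambda .
$$
\item The solution is unique among those in $L^\infty(0,T;L^2\cap L^\infty)$ for which $\nabla U\in L^1(0,T;L^\infty)$ and $(p,S)$ stays in a compact subset of $\cO$.
\end{enumerate}
The constants depend on $M$, on the exponents, on $D_*$, on $\cO_0$ and on the equation of state. They do not depend on $\Lambda$.
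\end{thm}

By (1) and (2), the class of data in the theorem is preserved by the evolution. The condition on $W_0$ holds automatically in the usual setting of the patch problem.

\begin{thm}\label{cor}
Let $0<\sigma<1$ and let $D$ be a bounded $C^{1+\sigma}$ domain. Assume that $p_0\in H^3$, $(v_0,S_0)\in H^1$, $\dv v_0\in H^2$, and that $(p_0,S_0)$ takes values in $\cO_0$. Assume also that $\omega_0$ and $\nabla S_0$ have compact support and belong to $C^\sigma_D$. If $\sigma\le1/4$, suppose in addition that they belong to $H^\alpha$ for some $\alpha>1/4$. Then \eqref{euler} has a unique local solution as in Theorem \ref{main}, and the patch structure persists with the same exponent $\sigma$.
\end{thm}

\begin{proof}
A compactly supported $f\in C^\sigma_D$ satisfies $\|f(\cdot+z)-f\|_2^2\le C(|z|^{2\sigma}+|z|)$ for $|z|\le1$. It thus lies in $H^\alpha$ for all $\alpha<\min\{\sigma,1/2\}$. In both cases we can therefore choose $\alpha\in(1/4,1/2)$ with $\sigma<\alpha+1/2$ and $(\omega_0,\nabla S_0)\in H^\alpha$. Lemma \ref{lem:patch} below shows that $\nabla v_0$ is bounded. Hence $\nabla U_0$ belongs to the algebra $H^\alpha\cap L^\infty$, and $U_0\in H^1\cap W^{1,12}$. By \eqref{defW}, $W_0$ is a sum of terms linear in $(\Delta p_0,\nabla b_0)\in H^1$ and terms quadratic in $\nabla U_0$, with bounded Lipschitz coefficients. So $W_0\in H^\alpha$ and Theorem \ref{main} applies.
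\end{proof}

\begin{remark}
For $\sigma>1/4$, Theorem \ref{cor} covers every compactly supported incompressible patch in $C^\sigma_D$, taken with constant pressure and entropy. For every $\sigma\in(0,1)$ it covers the vortex rings $\omega_0=(-x_2,x_1,0)1_D$, with $D$ any axisymmetric $C^{1+\sigma}$ domain. If the vorticity does not belong to $H^{1/4+}$, the assumption on $W_0$ is a true compatibility condition. We do not claim that the number $1/4$ is optimal.
\end{remark}

We close this section with the estimate taken from \cite{GG}.

\begin{thm}[{\cite[Theorem 2.3]{GG}}]\label{thm:GG}
Let $0<\gamma<1$, let $R=\partial_i\partial_j\Delta^{-1}$, and let $D\subset\R^3$ be a bounded $C^{1+\gamma}$ domain. Then
$$
[R1_D]_{\gamma,D}+[R1_D]_{\gamma,\R^3\setminus\overline D}\le C(1+|\partial D|)\,P(\|D\|_*+\|D\|_{\Lip})\,(1+\|D\|_{\dot C^{1+\gamma}}),
$$
where $P$ is a polynomial. The quantities $\|D\|_*$, $\|D\|_{\Lip}$ and $\|D\|_{\dot C^{1+\gamma}}$ are the arc-chord constant, the Lipschitz constant and the $C^\gamma$ seminorm of the gradient of the charts of $\partial D$.
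\end{thm}

Let $d_*$ be the signed distance to $\partial D_*$, positive inside, and let $D_*^\lambda=\{d_*>\lambda\}$ for small $|\lambda|$. We only apply Theorem \ref{thm:GG} to domains $D=Y(D_*^\lambda)$, where $Y$ is a $C^1$ diffeomorphism of $\R^3$ with
\begin{equation}\label{bilip}
\|\nabla Y\|_\infty+\|\nabla Y^{-1}\|_\infty\le L .
\end{equation}
The charts are those induced by one fixed atlas of $\partial D_*$. The estimate then reads
\begin{equation}\label{GGused}
[R1_D]_{\gamma,D}+[R1_D]_{\gamma,\R^3\setminus\overline D}\le C(L)\big(1+[\nabla Y]_{\gamma,\partial D_*^\lambda}\big).
\end{equation}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

From now on $R$ stands for the identity or for one of the operators $\partial_i\partial_j\Delta^{-1}$. We set $\Pi=\nabla\Delta^{-1}\dv$, and we fix a compact neighborhood $\cO_1\subset\cO$ of $\cO_0$. We denote by $C_M$ any constant with the dependence stated in Theorem \ref{main}.

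To keep $\Lambda$ out of the estimates we use the concave modulus $\mu(r)=\min\{r^{\sigma_0},\Lambda r^\sigma\}$ and the norm
$$
\|f\|_{\cC(\Omega)}=\sup_\Omega|f|+\sup_{x\ne x'\in\Omega}\frac{|f(x)-f(x')|}{\mu(|x-x'|)}\approx\sup_\Omega|f|+[f]_{\sigma_0,\Omega}+\Lambda^{-1}[f]_{\sigma,\Omega}.
$$
The space $\cC=\cC(\R^3)$ is an algebra, and $\|f\|_\cC\le C\|f\|_{C^\sigma}$. The $\cC$ norm of $\nabla\Psi$ is at most $C_M$, and so are the norms of $(\omega_0,\nabla S_0)$ on each side of $\partial D$. By McShane's formula, followed by a truncation, any $f\in\cC(\Omega)$ extends to $\R^3$ with the same norm.

\subsection{Singular integrals on nested patches.}\label{sub:nested}

\begin{lemma}\label{lem:patch}
Let $D=Y(D_*^\lambda)$, with $Y$ as in \eqref{bilip}, and let $\kappa\ge1+\|\nabla Y\|_{\cC(\partial D_*^\lambda)}$. Then
$$
\|R(f1_D)\|_{\cC(D)}+\|R(f1_D)\|_{\cC(\R^3\setminus\overline D)}\le C(L)\,\kappa\,\|f\|_\cC .
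$$
\end{lemma}

\begin{proof}
Apply \eqref{GGused} with $\gamma=\sigma_0$ and with $\gamma=\sigma$. Because the bound is linear, we get
$$
[R1_D]_{\sigma_0}+\Lambda^{-1}[R1_D]_\sigma\le C\kappa
$$
on each side of $\partial D$. Together with $\|R1_D\|_2\le C$, this gives $\|R1_D\|_\infty\le C\kappa$. Let $H$ be the principal value kernel of $R$. By Cotlar's inequality \cite{Stein},
\begin{equation}\label{cotlar}
\Big|\int_{D\setminus B(x,r)}H(x-y)\,dy\Big|\le C\kappa\qquad\text{for all } x\in\R^3,\ r>0 .
\end{equation}
We write
$$
R(f1_D)=f\,R1_D+G,\qquad G(x)=\int_DH(x-y)(f(y)-f(x))\,dy .
$$
The first term obeys the desired bound, and $|G|\le C\|f\|_\cC$. Let $d=|x-x'|$ and $\gamma\in\{\sigma_0,\sigma\}$. The ball $B(x,2d)$ contributes at most $C[f]_\gamma d^\gamma$ to $G(x)-G(x')$. The remaining part is
$$
\int_{D\setminus B(x,2d)}\big(H(x-y)-H(x'-y)\big)(f(y)-f(x'))\,dy+(f(x')-f(x))\int_{D\setminus B(x,2d)}H(x-y)\,dy .
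$$
By $|\nabla H(z)|\le C|z|^{-4}$ and \eqref{cotlar}, it is at most $C\kappa[f]_\gamma d^\gamma$.
\end{proof}

Fix a smooth function $\chi$ that vanishes on $(-\infty,-1]$, equals $1$ on $[1,\infty)$, and increases strictly in between. For large $n$ and a smooth $Y$ satisfying \eqref{bilip}, let
\begin{equation}\label{defu}
u=\chi(n\,d_*\circ Y^{-1}),\qquad D_s=\{u>s\},\quad 0<s<1 .
\end{equation}
Each $D_s$ has the form $Y(D_*^\lambda)$ with $|\lambda|<1/n$, and $u=s$ on $\partial D_s$. We define $\cA(u)$ as the space of functions
$$
f(x)=\Phi(x,u(x)),\qquad s\mapsto\Phi(\cdot,s)\ \text{Lipschitz from }[0,1]\text{ to }\cC .
$$
Its norm is the infimum, over all such $\Phi$, of
$$
\sup_s\|\Phi(\cdot,s)\|_\cC+\sup_{s\ne s'}\frac{\|\Phi(\cdot,s)-\Phi(\cdot,s')\|_\cC}{|s-s'|}.
$$
The following properties are immediate, with constants independent of $n$ and $\Lambda$. The space $\cA(u)$ is an algebra containing $\cC$. Its norm dominates the $L^\infty$ norm and the $\cC(\partial D_s)$ norms. If $X$ is bi-Lipschitz, then $f\mapsto f\circ X$ is an isomorphism from $\cA(u\circ X^{-1})$ onto $\cA(u)$, with bounds given by the Lipschitz constants of $X$ and $X^{-1}$.

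\begin{lemma}\label{lem:alg}
Let $u$ be as in \eqref{defu}, and let $\kappa\ge1+\|\nabla Y\|_{\cC(\partial D_*^\lambda)}$ for all $|\lambda|<1/n$. Then, for $f\in H^\infty$,
$$
\|Rf\|_{\cA(u)}\le C(L)\,\kappa\,\big(\|f\|_{\cA(u)}+\|f\|_2\big).
$$
\end{lemma}

\begin{proof}
Choose a nearly optimal $\Phi$. For almost every $s$, the derivative $f_s=\partial_s\Phi(\cdot,s)$ exists at all rational points. By equicontinuity it then exists everywhere, and $\|f_s\|_\cC\le2\|f\|_{\cA(u)}$. With $f_*=\Phi(\cdot,0)$ we have
$$
f=f_*+\int_0^1f_s1_{D_s}\,ds .
$$
In particular $\|f_*\|_2\le\|f\|_2+C\|f\|_{\cA(u)}$, and the classical H\"older estimate bounds $Rf_*$ in $\cC$. By Lemma \ref{lem:patch}, the restrictions of $R(f_s1_{D_s})$ to $D_s$ and to $\R^3\setminus\overline{D_s}$ have extensions $g_s^+$ and $g_s^-$ of $\cC$ norm at most $C\kappa\|f\|_{\cA(u)}$. They are measurable in $s$, since the infimum in McShane's formula can be taken over rational points. Set
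$$
\widetilde\Phi(\cdot,s)=Rf_*+\int_0^1g_r^-\,dr+\int_0^s(g_r^+-g_r^-)\,dr .
$$
Then $Rf(x)=\widetilde\Phi(x,u(x))$ almost everywhere. Both sides are continuous, so the identity holds everywhere.
\end{proof}

\subsection{The acoustic system.}\label{sub:eq}

Let $U$ be a smooth solution. We let $g$ denote the collection $(\nabla v,a,\nabla S)$ or any of its components, and $\varphi$ any smooth function of $(p,S)$. Notice that $\nabla\varphi$ and $D_t\varphi$ are sums of terms $\varphi g$. We use two schematic notations:
$$
\cQ=\text{a finite sum of terms }\varphi\,g\,g,\qquad \cF=\text{a finite sum of terms }\varphi\,g\,RW\ \text{ and }\ \varphi\,g\,R\cQ .
$$
From \eqref{defW} and $a=-\rho^{-1}\nabla p$ we obtain
\begin{equation}\label{elliptic}
\begin{gathered}
\dv a=\beta+\cQ,\qquad\curl a=\cQ,\qquad\nabla(c^2b)=\eta+\cQ,\\
\Delta p=-\rho\beta+\cQ_1,\qquad\nabla b=c^{-2}\eta+\cQ_2,
\end{gathered}
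\end{equation}
where $\cQ_1$ and $\cQ_2$ are of type $\cQ$. Thus each entry of $\nabla a$ is a sum of terms $R\beta$ and $R\cQ$. Since
$$
D_t\nabla v=\nabla a-(\nabla v)^2,\qquad D_ta=\eta,\qquad D_t\nabla S=-(\nabla v)^\top\nabla S,
$$
it follows that
\begin{equation}\label{Dtg}
D_tg=\sum RW+\sum R\cQ,\qquad D_t\cQ=\cF .
\end{equation}
Now we apply $D_t$ to the identities $\beta=\dv a-\tr(\nabla v)^2$, $\eta=c^2\nabla b+\cQ$ and $\curl a=\cQ$. Using $D_t\nabla f=\nabla D_tf-(\nabla v)^\top\nabla f$, we find
\begin{equation}\label{system}
D_t\beta-\dv\eta=F_1,\qquad D_t\eta-c^2\nabla\beta=c^2F_2,\qquad\curl\eta=F_3,
\end{equation}
with $F_1$, $F_2$, $F_3$ of type $\cF$. For instance, $F_1=-3\tr(\nabla v\nabla a)+2\tr(\nabla v)^3$. The last identity in \eqref{system} involves no time derivative, so it holds for every smooth state.

We have $B^\alpha\subset L^r$ for $2\le r<6/(3-2\alpha)$. As $\alpha>1/4$, this includes $r=12/5$. Since $\frac1{12}+\frac5{12}=\frac12$,
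\begin{equation}\label{QF}
\text{bounds on }\|g\|_{L^2\cap L^{12}}\text{ and }\|W\|_{L^2\cap L^{12/5}}\text{ give bounds on }\|\cQ\|_{L^2\cap L^6}\text{ and }\|\cF\|_2 .
\end{equation}

\subsection{Approximation of the data.}\label{sub:data}

Let $\zeta_n$ be a standard mollifier and $\Psi_n=\zeta_n*\Psi$. The gradients $\nabla\Psi_n$ converge uniformly to $\nabla\Psi$. Hence, for large $n$, $\Psi_n$ is a diffeomorphism with $\|\nabla\Psi_n\|_\cC+\|\nabla\Psi_n^{-1}\|_\infty\le C_M$. Let $u_n$ be given by \eqref{defu} with $Y=\Psi_n$. Then $u_n\to1_D$ locally uniformly away from $\partial D$.

\begin{lemma}\label{lem:data}
For large $n$ there are $U_0^n\in H^\infty$, converging to $U_0$ in $H^1\cap W^{1,6}$, such that
$$
\|U_0^n\|_{H^1\cap W^{1,12}}+\|(\omega_0^n,\nabla S_0^n)\|_{\cA(u_n)}+\|W_0^n\|_{B^\alpha}\le C_M .
$$
\end{lemma}

\begin{proof}
\textbf{Step 1: Vorticity and entropy.} Let $h$ be $\omega_0$ or $\nabla S_0$. Let $h^+,h^-\in\cC$ extend its restrictions to $D$ and to $\R^3\setminus\overline D$; note that $h^-\in L^2$. The functions
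$$
h_n=\zeta_n*h^-+\big(\zeta_n*(h^+-h^-)\big)u_n\in H^\infty
$$
are bounded in $\cA(u_n)$ and converge to $h$ in $L^2\cap L^{12}$. Call them $\widetilde\omega_n$ and $\widetilde G_n$ in the two cases, and put
$$
v_n=P_0v_0-P_{>0}\Delta^{-1}\curl\widetilde\omega_n,\qquad S_n=P_0S_0+P_{>0}\Delta^{-1}\dv\widetilde G_n .
$$
These converge in $H^1\cap W^{1,12}$ to $v_0-P_{>0}\nabla\Delta^{-1}b_0$ and to $S_0$. By Lemma \ref{lem:alg}, $\curl v_n$ and $\nabla S_n$ are bounded in $\cA(u_n)$.

\smallskip
\noindent\textbf{Step 2: Pressure and divergence.} Let $\mathcal Y=(H^1\cap W^{1,6})\times(L^2\cap L^6)$. To a pair $(p,b)\in\mathcal Y$ we attach the state
$$
U=(p,\ v_n+P_{>0}\nabla\Delta^{-1}b,\ S_n).
$$
With $(\beta^\sharp,\eta^\sharp)=P_{\le n}W_0$ and $k_0\ge3$, we solve
\begin{equation}\label{fixed}
\begin{aligned}
p&=P_{\le k_0}p_0+P_{>k_0}\Delta^{-1}(-\rho\beta^\sharp+\cQ_1),\\
b&=P_{\le k_0}b_0+P_{>k_0}\Delta^{-1}\dv(c^{-2}\eta^\sharp+\cQ_2),
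\end{aligned}
\end{equation}
where $\rho$, $c$, $\cQ_1$ and $\cQ_2$ are evaluated at $U$.

Consider a ball of $\mathcal Y$ centered at $(p_0,b_0)$, so small that $(p,S_n)$ takes values in $\cO_1$. On this ball the two expressions in parentheses are Lipschitz maps into $L^2\cap L^{12/5}$, with constant $C_M$. By Bernstein's inequality, $P_{>k_0}\nabla\Delta^{-1}$ and $P_{>k_0}\Delta^{-1}$ map $L^2\cap L^{12/5}$ into $L^2\cap L^6$ with norm at most $C2^{-k_0/4}$. So the right side of \eqref{fixed} has Lipschitz constant at most $1/2$ for some $k_0\le C_M$.

The last two identities in \eqref{elliptic} hold for $U_0$. Therefore the image of $(p_0,b_0)$ tends to $(p_0,b_0)$ as $n\to\infty$. For large $n$ we obtain fixed points, which converge to $(p_0,b_0)$. We let $U_0^n$ be the corresponding states. Since $P_0(b-b_0)=0$, their velocity has divergence $b$ and vorticity $\curl v_n$.

\smallskip
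\noindent\textbf{Step 3: Bounds.} By \eqref{fixed}, $\nabla^2p$ and $\nabla b$ are bounded in $L^2\cap L^{12/5}$. Hence $g$ is bounded in $L^2\cap L^{12}$. For fixed $n$, a second use of \eqref{fixed} gives $g\in H^1\cap W^{1,6}\subset L^\infty$. Then $g\in H^j$ implies $g\in H^{j+1}$, so $U_0^n\in H^\infty$.

By \eqref{elliptic}, $W_0^n=(\beta,\eta)$ is bounded in $L^2\cap L^{12/5}$. Comparing \eqref{elliptic} with \eqref{fixed}, we get
\begin{align*}
\rho(\beta-\beta^\sharp)&=-P_{\le k_0}(\Delta p_0+\rho\beta^\sharp-\cQ_1),\\
\dv\big(c^{-2}(\eta-\eta^\sharp)\big)&=P_{\le k_0}\big(\Delta b_0-\dv(c^{-2}\eta^\sharp+\cQ_2)\big).
\end{align*}
The right sides are bounded in every $H^j$. It follows that $\beta-\beta^\sharp$ is bounded in $H^1$ and that $\dv(\eta-\eta^\sharp)$ is bounded in $L^2$. Moreover, $\curl\eta=F_3$ is bounded in $L^2$ by \eqref{QF}. Thus
$$
\|P_kW_0^n\|_2\le C\|P_kW_0\|_2+C_M2^{-k},
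$$
which completes the proof.
\end{proof}

The system \eqref{euler} is symmetrizable hyperbolic. The data $U_0^n$ therefore generate an $H^\infty$ solution. It can be continued as long as $(p,S)$ stays in $\cO_1$ and $\int\|\nabla U\|_\infty\,dt$ stays finite \cite{Majda,BCD}. In the next two subsections we estimate this solution, omitting the index $n$.

\subsection{Regularity of the sound waves.}\label{sub:sound}

As $\alpha>1/4$, we can choose
$$
2<q<\frac1{1-2\alpha},\qquad\delta_1=\alpha+\frac1{2q}-\frac12\in\Big(0,\alpha-\frac14\Big),\qquad\delta=\frac{\delta_1}2 .
$$
We introduce
$$
\Sigma(t)=\sum_{k\ge0}2^{-k(1-\delta)}\|P_kW\|_\infty,\qquad\Gamma(t)=1+\|g\|_\infty+\Sigma(t),
$$
and the Lagrangian quantities
$$
A=\nabla_yX,\qquad\varpi=(\det A)\,A^{-1}\,\omega\circ X .
$$
Since $\varpi=\curl_y(A^\top v\circ X)$, we have $\partial_t\varpi=\curl_y(A^\top a\circ X)$. This is the Cauchy formula with baroclinic term:
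\begin{equation}\label{cauchy}
\partial_t\varpi=\nabla S_0\times\big(\varphi_0\,A^\top a\circ X\big),\qquad\varphi_0=-(\partial_S\log\rho)\circ X .
\end{equation}

We argue by continuity. Assume that on $[0,T]$ the pair $(p,S)$ takes values in $\cO_1$, and that
\begin{equation}\label{boot}
\|\Gamma\|_{L^q(0,T)}\le1,\qquad\|U\|_2+\|g\|_{L^2\cap L^{12}}+\|W\|_{B^\alpha}+\|(A,\varpi)\|_{\cA(u)}\le K .
\end{equation}
We shall improve these bounds for suitable $K$ and $T$ depending only on $M$. Constants $C_M$ do not depend on $K$, while those hidden in $\lesssim$ may. By $o(1)$ we mean a quantity that tends to zero with $T$ for fixed $K$. Everything is uniform in $n$ and $\Lambda$.

From \eqref{boot} we get $T\le1$, $\|v\|_\infty\lesssim1$ and $\int_0^T\Gamma^2\,dt\le T^{1-2/q}$. The maps $X$ and $X^{-1}$ are Lipschitz with an absolute constant. In particular,
\begin{equation}\label{transport}
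\|f(t)\|_2\le C\|f(0)\|_2+C\int_0^t\|D_tf\|_2\,dt' .
\end{equation}

We need three commutator estimates. Let $\mathcal L_k$ be the convolution with $H_k=2^{3k}H_0(2^k\cdot)$, where $H_0$ is a Schwartz function. For $\phi$ Lipschitz, an integration by parts gives
$$
[\mathcal L_k,\phi]\partial_jf(x)=\int\Big(\partial_jH_k(x-y)(\phi(y)-\phi(x))-H_k(x-y)\partial_j\phi(y)\Big)(f(y)-f(x))\,dy .
$$
As $\|f(\cdot+z)-f\|_2\le C|z|^\alpha\|f\|_{B^\alpha}$, we deduce
\begin{equation}\label{comm}
\begin{gathered}
\|[\mathcal L_k,\phi]\partial_jf\|_2\le C\|\nabla\phi\|_\infty\min\{\|f\|_2,\,2^{-k\alpha}\|f\|_{B^\alpha}\},\\
\|[\mathcal L_k,\phi]f\|_2\le C2^{-k}\|\nabla\phi\|_\infty\|f\|_2 .
\end{gathered}
\end{equation}
The first bound applies to $[D_t,\mathcal L_k]=\sum_j[v_j,\mathcal L_k]\partial_j$. The third estimate is Calder\'on's theorem \cite{Calderon}:
\begin{equation}\label{calderon}
\|[D_t,R]f\|_2\le C\|\nabla v\|_\infty\|f\|_2 .
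\end{equation}
From \eqref{system}, \eqref{QF} and \eqref{comm} we obtain
\begin{equation}\label{DtW}
\|D_tP_{\le k}W\|_2\lesssim2^{k(1-\alpha)}\Gamma .
\end{equation}

\smallskip
\noindent\textbf{Step 1: The sources are slow.} Let $F$ be of type $\cF$. Define $F^k$ by replacing each term $\varphi gRW$ by $\varphi gRP_{\le k}W$, and leaving the terms $\varphi gR\cQ$ unchanged. We claim that
\begin{equation}\label{slow}
\|F^k\|_2\lesssim1,\qquad\|F-F^k\|_2\lesssim2^{-k\alpha}\Gamma,\qquad\|D_tF^k\|_2\lesssim2^{k(1-\alpha)}\Gamma^2 .
\end{equation}
The first bound follows as in \eqref{QF}. The second follows from $\|g\|_\infty\le\Gamma$ and $\|P_{>k}W\|_2\lesssim2^{-k\alpha}$.

For the third, we first let $D_t$ act on the last factor. By \eqref{DtW}, \eqref{calderon} and $D_t\cQ=\cF$,
$$
\|\varphi g\,D_tRP_{\le k}W\|_2+\|\varphi g\,D_tR\cQ\|_2\lesssim2^{k(1-\alpha)}\Gamma^2 .
$$
Next, by \eqref{Dtg}, $D_t(\varphi g)$ is a sum of terms $\varphi RW$ and $\varphi R\cQ$. The functions $RW$, $RP_{\le k}W$ and $R\cQ$ are bounded in $L^{12/5}$, while
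$$
\|R\cQ\|_{12}\lesssim\|g\|_\infty\|g\|_{12}\lesssim\Gamma .
$$
So every product containing a factor $R\cQ$ is $\lesssim\Gamma$ in $L^2$. The only products left have the form $R'W\cdot RP_{\le k}W$, where $R'$ is another operator of type $R$. We have $\|RP_jW\|_\infty\lesssim2^j\Gamma$ and $\|RP_jW\|_2\lesssim2^{-j\alpha}$. Interpolating and summing over $j\le k$,
$$
\|RP_{\le k}W\|_\infty\lesssim2^k\Gamma,\qquad\|RP_{\le k}W\|_4^2\lesssim2^{k(1-\alpha)}\Gamma .
$$
Consequently
$$
\|R'W\cdot RP_{\le k}W\|_2\le\|R'P_{>k}W\|_2\|RP_{\le k}W\|_\infty+\|R'P_{\le k}W\|_4\|RP_{\le k}W\|_4\lesssim2^{k(1-\alpha)}\Gamma .
$$
This proves \eqref{slow}.

\smallskip
\noindent\textbf{Step 2: Elliptic correction.} For $k\ge1$ we define $V=(z,w)$ by
$$
z=P_k\beta+\Delta^{-1}\dv P_kF_2^k,\qquad w=\Pi P_k\eta+\nabla\Delta^{-1}P_kF_1^k .
$$
The Fourier transform of $V$ is supported where $|\xi|\approx2^k$, and $w=\Pi w$. By \eqref{slow} and $\curl\eta=F_3$,
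\begin{equation}\label{VW}
\|V-P_kW\|_2\lesssim2^{-k},\qquad\|V-P_kW\|_\infty\lesssim2^{k/2}.
\end{equation}
A direct computation from \eqref{system} gives
\begin{equation}\label{Veq}
D_tz-\dv w=\cE_1,\qquad D_tw-c^2\nabla z=\cE_2,
\end{equation}
where
\begin{align*}
\cE_1&=P_k(F_1-F_1^k)+[D_t,P_k]\beta+D_t\Delta^{-1}\dv P_kF_2^k,\\
\cE_2&=c^2\Pi P_k(F_2-F_2^k)+[D_t,\Pi P_k]\eta+[\Pi P_k,c^2](\nabla\beta+F_2)+D_t\nabla\Delta^{-1}P_kF_1^k .
\end{align*}
The last term in each line has the form $2^{-k}D_t\mathcal L_kF^k$. By \eqref{comm}, its $L^2$ norm is
$$
\lesssim2^{-k}\big(\|D_tF^k\|_2+\Gamma\|F^k\|_2\big).
$$
Using \eqref{comm} and \eqref{slow} for all the terms, we conclude that $\cE=(\cE_1,\cE_2)$ satisfies
\begin{equation}\label{error}
\|\cE\|_2\lesssim2^{-k\alpha}\Gamma^2 .
\end{equation}

\smallskip
\noindent\textbf{Step 3: Energy estimates.} Differentiate $\int(z^2+c^{-2}|w|^2)\,dx$ in time. The terms $z\dv w$ and $w\cdot\nabla z$ cancel after integration, and Gr\"onwall's lemma yields
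$$
\|V(t)\|_2\le C_M\Big(\|V(0)\|_2+\int_0^t\|\cE\|_2\,dt'\Big).
$$
By \eqref{VW} and \eqref{error},
$$
2^{k\alpha}\|P_kW(t)\|_2\le C_M+C(K)2^{-k(1-\alpha)}+o(1).
$$
Choose $k_1=k_1(K)$ so that the middle term is at most $1$ for $k\ge k_1$. For $k<k_1$, estimates \eqref{transport} and \eqref{DtW} give $2^{k\alpha}\|P_kW(t)\|_2\le C_M+o(1)$. So, for small $T$,
\begin{equation}\label{Wgood}
\|W\|_{B^\alpha}\le C_M .
\end{equation}

We turn to the lower order norms. By \eqref{euler} and \eqref{Dtg}, $D_tU$ and $D_tg$ are $\lesssim1$ in $L^2$. Hence $\|U\|_2\le C_M$ for small $T$, and $g\circ X-g(0)$ is $o(1)$ in $L^2$. This difference is $\lesssim1$ in $L^{12}$, so it is $o(1)$ in $L^6$. Thus $\|g\|_{L^2\cap L^6}\le C_M$ and $\|\cQ\|_{L^2\cap L^3}\le C_M$.

Since $\alpha>1/4$ and $\sigma<\alpha+1/2$, we can fix $r$ with
$$
12\le r<\frac6{1-2\alpha},\qquad1-\frac3r\ge\sigma .
$$
Then $r_*=3r/(3+r)$ satisfies $2<r_*<6/(3-2\alpha)<3$. By \eqref{elliptic} and \eqref{Wgood}, $\nabla a$ and $\nabla(c^2b)$ are bounded by $C_M$ in $L^2\cap L^{r_*}$. Therefore $\|(a,b)\|_r\le C_M$. Formula \eqref{cauchy} and the identity $\nabla S\circ X=A^{-\top}\nabla S_0$ give $\|(\omega,\nabla S)\|_\infty\le C_M$. Recovering $\nabla v$ from $b$ and $\omega$, we arrive at
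\begin{equation}\label{ggood}
\|U\|_2+\|g\|_{L^2\cap L^r}+\|U\|_{C^\sigma}\le C_M .
\end{equation}
Finally, $|p\circ X-p_0|\le C_M\int_0^T\Gamma\,dt=o(1)$. For small $T$ and large $n$, the pair $(p,S)$ therefore stays in a fixed compact subset of the interior of $\cO_1$.

\smallskip
\noindent\textbf{Step 4: Dispersive estimates.} We use the Strichartz estimate for the flat wave equation in $\R^3$ \cite{BCD,KeelTao}. It states that, for $q>2$ and $\widehat f$ supported where $|\xi|\approx2^k$,
\begin{equation}\label{flat}
\|e^{\pm it|\nabla|}f\|_{L^q(\R;L^\infty)}\le C2^{k(3/2-1/q)}\|f\|_2 .
\end{equation}
Let $\tau=2^{-k/2}$. Divide $[0,T]$ into at most $2/\tau$ intervals $I$ of length at most $\tau$, and put $\Gamma_I=\tau^{-1}\int_I\Gamma\,dt$. Take $\psi\in C_c^\infty$ equal to $1$ on $[-1,1]^3$, and set $\psi_j(x)=\psi((x-x_j)/\tau)$, where $x_j$ runs over $\tau\mathbb Z^3$.

Let $\widetilde P_k$ be a slightly wider projection than $P_k$, and let $\mathcal L(z,w)=(\widetilde P_kz,\Pi\widetilde P_kw)$, so that $\mathcal LV=V$. We localize by setting $V_j=(z_j,w_j)=\mathcal L(\psi_jV)$. The Cauchy-Schwarz inequality, applied to the kernel of $[\psi_j,\mathcal L]$, gives
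$$
\|\psi_jV-V_j\|_\infty\lesssim(2^k\tau)^{-1}2^{3k/2}\|V\|_2\lesssim2^{k(1-\alpha)} .
$$
Hence
\begin{equation}\label{supj}
\|V\|_\infty\lesssim\sup_j\|V_j\|_\infty+2^{k(1-\alpha)} .
\end{equation}

Fix $I$, with left endpoint $t_I$. Let $\bar v_j$ and $\bar c_j$ be the values of $v$ and $c$ at $(x_j,t_I)$. The space and time derivatives of $v$ and $c$ are $\lesssim\Gamma$. On $\operatorname{supp}\psi_j\times I$ we therefore have
$$
|v-\bar v_j|+|c^2-\bar c_j^2|\lesssim\tau(\Gamma(t)+\Gamma_I).
$$
By \eqref{Veq},
$$
\big((\partial_t+\bar v_j\cdot\nabla)z_j-\dv w_j,\ (\partial_t+\bar v_j\cdot\nabla)w_j-\bar c_j^2\nabla z_j\big)=\mathcal Le_j,
$$
where
$$
|e_j|\lesssim1_{\operatorname{supp}\psi_j}\big(|\cE|+\tau^{-1}|V|+\tau(\Gamma+\Gamma_I)|\nabla V|\big).
$$
The supports have bounded overlap, $\|\nabla V\|_2\lesssim2^{k(1-\alpha)}$, and $2^k\tau^2=1$. Together with \eqref{error}, this yields
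$$
\int_I\Big(\sum_j\|e_j\|_2^2\Big)^{1/2}dt\lesssim2^{-k\alpha}\Big(1+\Gamma_I+\int_I\Gamma^2\,dt\Big).
$$

Since $w_j$ is a gradient, the constant coefficient system above reduces to two half-wave equations after the translation $x\mapsto x-t\bar v_j$. We apply \eqref{flat} and Duhamel's formula, and sum the squares over $j$ with Minkowski's inequality. The result is
$$
\Big\|\sup_j\|V_j\|_\infty\Big\|_{L^q(I)}\le\Big(\sum_j\|V_j\|_{L^q(I;L^\infty)}^2\Big)^{1/2}\lesssim2^{k(3/2-1/q-\alpha)}\Big(1+\Gamma_I+\int_I\Gamma^2\,dt\Big).
$$
By \eqref{boot}, $\sum_I\Gamma_I^q\le\tau^{-1}$ and $\sum_I\int_I\Gamma^2\,dt\le1$. Summing the $q$-th powers over $I$ thus costs a factor $\tau^{-1/q}=2^{k/(2q)}$. Recalling \eqref{supj}, \eqref{VW} and the definition of $\delta_1$, we obtain
$$
\|P_kW\|_{L^q(0,T;L^\infty)}\lesssim2^{k(1-\delta_1)} .
$$
Bernstein's inequality bounds the same norm by $C(K)T^{1/q}2^{3k/2}$, also for $k=0$. As $\delta<\delta_1$, dominated convergence gives
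\begin{equation}\label{Sigma}
\|\Sigma\|_{L^q(0,T)}=o(1).
\end{equation}

We split the velocity into its acoustic and vortical parts,
$$
v=v^a+v^\omega,\qquad v^a=\nabla\Delta^{-1}b,\qquad v^\omega=-\Delta^{-1}\curl\omega .
$$
By \eqref{elliptic} and \eqref{QF}, for $k\ge1$,
$$
\|P_k(a,c^2b)\|_\infty\lesssim2^{-k}\|P_kW\|_\infty+2^{-k/2}.
$$
Since $(p,S)$ is bounded in $W^{1,12}\subset C^{3/4}$ and $b$ is bounded in $L^2$, we conclude that
\begin{equation}\label{acoustic}
\|(a,\nabla p,b)\|_{C^\delta}+\|\nabla v^a\|_\infty\lesssim1+\Sigma .
\end{equation}

\subsection{Regularity of the patch.}\label{sub:patch}

The exponent $\delta$ in \eqref{acoustic} may be much smaller than $\sigma$. To avoid a loss, we integrate the acoustic terms by parts in time. Let $f$, $\Theta$, $G$ and $J$ be smooth functions of $(y,t)$, with $f=\partial_t\Theta+G$. For two labels $y,y'$ write $\mathrm df=f(y)-f(y')$. Then
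$$
\mathrm d\!\int_0^tfJ=\int_0^t\big(f(y')\,\mathrm dJ+\mathrm dG\,J(y)-\mathrm d\Theta\,\partial_tJ(y)\big)+\big[\mathrm d\Theta\,J(y)\big]_0^t ,
$$
and therefore
\begin{equation}\label{parts}
\Big[\int_0^tfJ\Big]_\sigma\le\int_0^t\big(\|f\|_\infty[J]_\sigma+[G]_\sigma\|J\|_\infty\big)+\sup_{[0,t]}\,[\Theta]_\sigma\Big(2\sup_{[0,t]}\|J\|_\infty+\int_0^t\|\partial_tJ\|_\infty\Big).
\end{equation}

\smallskip
\noindent\textbf{Step 1: Deformation by the sound.} Let $\ell=\log(\rho/\rho(0,0))$, so that $D_t\ell=-b$. Then
$$
\nabla v^a=D_t\Theta+G,\qquad\Theta=-\nabla^2\Delta^{-1}\ell,\qquad G(x)=\int H(x-x')\,(v(x)-v(x'))\cdot\nabla\ell(x')\,dx',
$$
where $H$ is the kernel of $\nabla^2\Delta^{-1}$. By \eqref{ggood}, $\|\Theta\|_{C^\sigma}\le C_M$.

The kernel $H(x-x')(v(x)-v(x'))$ is $\lesssim\min\{\Gamma|x-x'|^{-2},|x-x'|^{-3}\}$, and its gradient in $x$ is $\lesssim\Gamma|x-x'|^{-3}$. Also $\|\nabla\ell\|_{L^2\cap L^\infty}\lesssim\Gamma$. It follows that $\|G\|_\infty\lesssim\Gamma^2$, and that the increments of $G$ at distance $d\le1$ are $\lesssim\Gamma^2d\,(1+|\log d|)$. Hence $[G]_\sigma\lesssim\Gamma^2$.

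Define the matrices $E$ and the vectors $Z$ by
$$
E=I+\int_0^t(\nabla v^a\circ X)\,E\,dt',\qquad Z=\int_0^t\varphi_0\,E^\top(a\circ X)\,dt' .
$$
By \eqref{acoustic}, $\int_0^T\|\nabla v^a\|_\infty\,dt=o(1)$. So $E$ and $E^{-1}$ are bounded, and $\int_0^T\|\partial_tE\|_\infty\,dt=o(1)$. We apply \eqref{parts} with $J=E$ and with $\Theta\circ X$, $G\circ X$. Gr\"onwall's lemma then gives $[E]_\sigma\le C_M$.

We apply \eqref{parts} once more, to the integral defining $Z$. Now $f=a\circ X=\partial_t(v\circ X)$ and $J=\varphi_0E$. By \eqref{ggood}, $v\circ X$ and $\varphi_0$ are bounded by $C_M$ in $C^\sigma$, and $\|\partial_tJ\|_\infty\lesssim\Gamma$. Altogether, for small $T$,
\begin{equation}\label{EZ}
\|(E,E^{-1},Z)\|_{C^\sigma}\le C_M .
\end{equation}

\smallskip
\noindent\textbf{Step 2: Deformation by the vorticity.} The function $u\circ X^{-1}$ has the form \eqref{defu} with $Y=X\circ\Psi_n$. This map satisfies \eqref{bilip} with $L\le C_M$. Moreover $\nabla Y=(A\circ\Psi_n)\nabla\Psi_n$, and the $\cA(u)$ norm of $A$ controls its $\cC$ norm on every level surface of $u$. So the hypothesis of Lemma \ref{lem:alg} holds with $\kappa\lesssim1$.

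By conservation of mass, $\omega\circ X=\rho_0^{-1}(\rho\circ X)A\varpi$. By \eqref{boot} and \eqref{ggood}, this is $\lesssim1$ in $\cA(u)$. The entries of $\nabla v^\omega$ are sums of terms $R\omega$, and Lemma \ref{lem:alg} gives
\begin{equation}\label{vortical}
\|\nabla v^\omega\circ X\|_{\cA(u)}\lesssim1 .
\end{equation}

Write $A=EA'$. Then $A'(0)=I$ and $\partial_tA'=E^{-1}(\nabla v^\omega\circ X)A$, so that $\|\partial_tA'\|_{\cA(u)}\lesssim1$. In terms of $A'$ and $Z$, formula \eqref{cauchy} integrates to
$$
\varpi=\omega_0+\nabla S_0\times\Big(A'^\top Z-\int_0^t(\partial_tA')^\top Z\,dt'\Big).
$$
All these time integrals converge in $C^\sigma$, and hence in $\cA(u)$. By \eqref{EZ} and Lemma \ref{lem:data}, for small $T$,
\begin{equation}\label{Agood}
\|(A,\varpi)\|_{\cA(u)}\le C_M .
\end{equation}
Since $\det A=\rho_0/(\rho\circ X)$, the same bound holds for $A^{-1}$, for $\omega\circ X$, and for $\nabla S\circ X=A^{-\top}\nabla S_0$.

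\smallskip
\noindent\textbf{Step 3: Closing the estimates.} By \eqref{acoustic} and \eqref{vortical}, $\Gamma\lesssim1+\Sigma$. Then \eqref{Sigma} shows that $\|\Gamma\|_{L^q(0,T)}=o(1)$. Choose $K$ to be twice the sum of the constants $C_M$ in \eqref{Wgood}, \eqref{ggood} and \eqref{Agood}. Then choose $T$ small. Both inequalities in \eqref{boot} improve by a factor of two, and $(p,S)$ stays in the interior of $\cO_1$.

The quantities in \eqref{boot} depend continuously on time for a smooth solution, and the bounds are strict at $t=0$. By the continuation criterion, for all large $n$ the solutions $U^n$ exist on a common interval $[0,T]$ and satisfy all the estimates above. Neither $T$ nor the constants depend on $n$ or $\Lambda$.

\subsection{Existence and uniqueness.}\label{sub:limit}

Divide the first equation in \eqref{euler} by $\rho c^2$ to make the system symmetric. For two solutions $U$ and $\widetilde U$ in the class described in (3), the $L^2$ energy estimate for the difference gives
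\begin{equation}\label{stab}
\|U(t)-\widetilde U(t)\|_2\le C\|U(0)-\widetilde U(0)\|_2\exp\Big(C\int_0^t\|(\nabla U,\nabla\widetilde U)\|_\infty\,dt'\Big).
\end{equation}
This proves (3). It also shows that $U^n$ converges in $C([0,T];L^2)$ to some $U$ with $U(0)=U_0$. The bound in $W^{1,12}$ makes the convergence uniform, so $U$ solves \eqref{euler} and inherits the bounds on $U^n$ and $\nabla U^n$ in (1). The flows $X^n$ and their inverses converge locally uniformly to the bi-Lipschitz maps $X$ and $X^{-1}$.

Fix $t\in[0,T]$. By \eqref{Agood} we can write
$$
\nabla X^n(y,t)=\Phi_n(y,u_n(y)),
$$
with $\Phi_n$ bounded in the space of Lipschitz maps from $[0,1]$ to $\cC$. By the Arzel\`a-Ascoli theorem, a subsequence of $\Phi_n$ converges locally uniformly to some $\Phi$ with the same bound. Since $u_n\to1_D$ away from $\partial D$,
$$
\nabla X(y,t)=\Phi(y,1_D(y))\qquad\text{almost everywhere.}
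$$
As $[f]_\sigma\le\Lambda\|f\|_\cC$, this gives $\|\nabla X(t)\|_{C^\sigma_D}\le C_M\Lambda$. The restriction of $X(t)$ to $\overline D$ is thus bi-Lipschitz and of class $C^{1+\sigma}$, so $D(t)$ is a $C^{1+\sigma}$ domain. The same argument applies to $(\omega^n,\nabla S^n)(t)$, with $u_n\circ(X^n)^{-1}\to1_{D(t)}$ in place of $u_n\to1_D$. This proves (2).

That argument also shows that, along a subsequence, $\omega^n(t)$ and $\nabla S^n(t)$ converge boundedly almost everywhere. By \eqref{elliptic}, $a^n(t)$ and $b^n(t)$ are bounded in $H^1$. Hence $\nabla U^n(t)\to\nabla U(t)$ in $L^2_{\mathrm{loc}}$, and we can pass to the limit in \eqref{defW}. The bound \eqref{Wgood} therefore holds for $W(t)$, which completes the proof of (1) and of the theorem. \qed

\begin{thebibliography}{99}

\bibitem{AnderssonZhang}
L.~Andersson and H.~Zhang.
\newblock Well-posedness for rough solutions of the 3D compressible Euler equations.
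\newblock arXiv:2208.10132, 2022.

\bibitem{BahouriChemin}
H.~Bahouri and J.-Y. Chemin.
\newblock \'Equations d'ondes quasilin\'eaires et estimations de Strichartz.
\newblock {\em Amer. J. Math.}, 121:1337--1377, 1999.

\bibitem{BCD}
H.~Bahouri, J.-Y. Chemin, and R.~Danchin.
\newblock {\em Fourier Analysis and Nonlinear Partial Differential Equations}.
\newblock Springer, 2011.

\bibitem{BertozziConstantin}
A.~L. Bertozzi and P.~Constantin.
\newblock Global regularity for vortex patches.
\newblock {\em Comm. Math. Phys.}, 152:19--28, 1993.

\bibitem{Calderon}
A.~P. Calder\'on.
\newblock Commutators of singular integral operators.
\newblock {\em Proc. Nat. Acad. Sci. U.S.A.}, 53:1092--1099, 1965.

\bibitem{Chemin}
J.-Y. Chemin.
\newblock Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 26:517--542, 1993.

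\bibitem{CoutandShkoller}
D.~Coutand and S.~Shkoller.
\newblock Regularity of the velocity field for Euler vortex patch evolution.
\newblock arXiv:1509.07778, 2015.

\bibitem{Depauw}
N.~Depauw.
\newblock Poche de tourbillon pour Euler 2D dans un ouvert \`a bord.
\newblock {\em J. Math. Pures Appl. (9)}, 78:313--351, 1999.

\bibitem{DLMS}
M.~M. Disconzi, C.~Luo, G.~Mazzone, and J.~Speck.
\newblock Rough sound waves in 3D compressible Euler flow with vorticity.
\newblock {\em Selecta Math. (N.S.)}, 28, 2022.

\bibitem{DutrifoyHmidi}
A.~Dutrifoy and T.~Hmidi.
\newblock The incompressible limit of solutions of the two-dimensional compressible Euler system with degenerating initial data.
\newblock {\em Comm. Pure Appl. Math.}, 57:1159--1177, 2004.

\bibitem{GSR}
P.~Gamblin and X.~Saint Raymond.
\newblock On three-dimensional vortex patches.
\newblock {\em Bull. Soc. Math. France}, 123:375--424, 1995.

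\bibitem{GG}
F.~Gancedo and E.~Garc\'ia-Ju\'arez.
\newblock Quantitative H\"older estimates for even singular integral operators on patches.
\newblock {\em J. Funct. Anal.}, 283, 2022.

\bibitem{GG2}
F.~Gancedo and E.~Garc\'ia-Ju\'arez.
\newblock Global regularity of 2D Navier-Stokes free boundary with small viscosity contrast.
\newblock {\em Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire}, 40:1319--1352, 2023.

\bibitem{Hoff}
D.~Hoff.
\newblock Dynamics of singularity surfaces for compressible, viscous flows in two space dimensions.
\newblock {\em Comm. Pure Appl. Math.}, 55:1365--1407, 2002.

\bibitem{Huang}
C.~Huang.
\newblock Singular integral system approach to regularity of 3D vortex patches.
\newblock {\em Indiana Univ. Math. J.}, 50:509--552, 2001.

\bibitem{KeelTao}
M.~Keel and T.~Tao.
\newblock Endpoint Strichartz estimates.
\newblock {\em Amer. J. Math.}, 120:955--980, 1998.

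\bibitem{LindbladLuo}
H.~Lindblad and C.~Luo.
\newblock A priori estimates for the compressible Euler equations for a liquid with free surface boundary and the incompressible limit.
\newblock {\em Comm. Pure Appl. Math.}, 71:1273--1333, 2018.

\bibitem{LukSpeck}
J.~Luk and J.~Speck.
\newblock The hidden null structure of the compressible Euler equations and a prelude to applications.
\newblock {\em J. Hyperbolic Differ. Equ.}, 17:1--60, 2020.

\bibitem{Majda}
A.~Majda.
\newblock {\em Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables}.
\newblock Springer, 1984.

\bibitem{MOV}
J.~Mateu, J.~Orobitg, and J.~Verdera.
\newblock Extra cancellation of even Calder\'on-Zygmund operators and quasiconformal mappings.
\newblock {\em J. Math. Pures Appl. (9)}, 91:402--431, 2009.

\bibitem{Metivier}
G.~M\'etivier.
\newblock Ondes soniques.
\newblock {\em J. Math. Pures Appl. (9)}, 70:197--268, 1991.

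\bibitem{MMV}
D.~Mitrea, M.~Mitrea, and J.~Verdera.
\newblock Characterizing regularity of domains via the Riesz transforms on their boundaries.
\newblock {\em Anal. PDE}, 9:955--1018, 2016.

\bibitem{Radu}
R.-O. Radu.
\newblock Existence and regularity for vortex patch solutions of the 2D Euler equations.
\newblock arXiv:2211.07808, 2022.

\bibitem{SableTougeron}
M.~Sabl\'e-Tougeron.
\newblock Ondes de gradients multidimensionnelles.
\newblock {\em Mem. Amer. Math. Soc.}, 106(511), 1993.

\bibitem{SmithTataru}
H.~F. Smith and D.~Tataru.
\newblock Sharp local well-posedness results for the nonlinear wave equation.
\newblock {\em Ann. of Math. (2)}, 162:291--366, 2005.

\bibitem{Stein}
E.~M. Stein.
\newblock {\em Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}.
\newblock Princeton University Press, 1993.

\bibitem{Tataru}
D.~Tataru.
\newblock Strichartz estimates for operators with nonsmooth coefficients and the nonlinear wave equation.
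\newblock {\em Amer. J. Math.}, 122:349--376, 2000.

\bibitem{Wang}
Q.~Wang.
\newblock Rough solutions of the 3-D compressible Euler equations.
\newblock {\em Ann. of Math. (2)}, 195:509--654, 2022.

\bibitem{Zhang}
H.~Zhang.
\newblock Improved local well-posedness in Sobolev spaces for two-dimensional compressible Euler equations.
\newblock arXiv:2512.08581, 2025.

\end{thebibliography}

\end{document}
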